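\documentclass{amsart}
\usepackage{amssymb,enumitem}
\setlist[enumerate,1]{label={\textnormal{(\arabic*)}}}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\mathbf e}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\hgt}{ht}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Dom}{Dom}
\DeclareMathOperator{\dist}{dist}

\title[Dimension of the postcritical set]{Hausdorff dimension of the postcritical set of neutral quadratic polynomials}
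\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Lim recently proved that the postcritical set of a neutral quadratic polynomial has zero area. We show that its Hausdorff dimension has a universal gap: it is at most $2-\delta$ if the rotation number is a Herman number, and it equals $2$ for every other irrational. The bound $2-\delta$ also holds for the boundary of the Siegel disk at every Brjuno rotation number. For all irrational rotation numbers, the postcritical set is porous at every point other than the fixed point. No gauge function improves on area for all rotation numbers at once.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{On neutral quadratic polynomials}

For an irrational number $\theta$, let
\[
f_\theta(z)=e^{2\pi i\theta}z+z^2,
\]
and let $P_\theta$ be the closure of the forward orbit of its critical point. If $\theta$ is a Brjuno number, then $f_\theta$ has a Siegel disk $Z_\theta$ about $0$, and $\partial Z_\theta\subset P_\theta$.

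Lim \cite{Lim26a} proved that $P_\theta$ always has zero area. Since $P_\theta$ can have Hausdorff dimension two \cite{CDY}, zero area cannot be replaced by a dimension bound for every $\theta$. We find exactly when it can. The answer is the Herman condition from the theory of analytic circle diffeomorphisms, recalled in \S\ref{ss:notation}.

\begin{thmx}[Dimension gap]\label{A}
There is a universal constant $\delta>0$ such that, for every irrational $\theta$,
\[
\dim_H P_\theta\le 2-\delta\ \text{ if $\theta$ is Herman},\qquad \dim_H P_\theta=2\ \text{ otherwise}.
\]
\end{thmx}

Herman numbers have full measure and include all Diophantine numbers. The upper bound comes from a statement that needs no arithmetic condition beyond the existence of the Siegel disk.

\begin{thmx}[Siegel boundaries]\label{B}
For every Brjuno number $\theta$, $\dim_H\partial Z_\theta\le 2-\delta$.
\end{thmx}

The zero area theorem can also be strengthened for all irrationals. Given a closed set $X$ and $z\in X$, call $t\in\mathbb R$ an \emph{$\epsilon$-porous scale} of $X$ at $z$ if the disk $\D(z,e^{-t})$ contains a disk of radius $\epsilon e^{-t}$ disjoint from $X$.

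\begin{thmx}[Porosity everywhere]\label{C}
There is a universal $\epsilon>0$ such that, for every irrational $\theta$, the set $P_\theta$ has arbitrarily large $\epsilon$-porous scales at every point $z\in P_\theta\setminus\{0\}$.
\end{thmx}

In terms of Hausdorff measures, nothing better than zero area holds for all $\theta$.

\begin{thmx}[No universal gauge]\label{D}
For every gauge function $\varphi$ with $\varphi(r)/r^2\to\infty$ as $r\to0$, there is an irrational $\theta$ such that $P_\theta$ has infinite Hausdorff $\varphi$-measure.
\end{thmx}

Since $P_\theta$ lies in the Julia set, Theorem \ref{A} gives:

\begin{corx}\label{E}
The Julia set of $f_\theta$ has Hausdorff dimension two for every non-Herman irrational $\theta$, and in particular whenever $0$ is a Cremer point.
\end{corx}

Herman \cite{Her85} proved that $\partial Z_\theta$ contains the critical point when $\theta$ is a Herman number. Whenever it does, $P_\theta=\partial Z_\theta$. Comparing Theorems \ref{A} and \ref{B} gives the converse.

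\begin{corx}\label{F}
Let $\theta$ be Brjuno. The critical point of $f_\theta$ lies on $\partial Z_\theta$ if and only if $\theta$ is Herman.
\end{corx}

A quadratic polynomial with a neutral cycle of irrational rotation number $\theta$ has a quadratic-like iterate hybrid equivalent to $f_\theta$ \cite{DH85}. Quasiconformal maps preserve the property of having dimension less than two \cite{GV73}. Hence:

\begin{corx}
The postcritical set of a quadratic polynomial with an irrationally neutral cycle has dimension less than two if and only if the rotation number is Herman. The boundary of every Siegel disk of a quadratic polynomial has dimension less than two.
\end{corx}

The earlier results closest to ours are the following.
\begin{enumerate}[label=(\roman*)]
\item \emph{Bounded type.} Here $P_\theta=\partial Z_\theta$ is a quasicircle, so its dimension is less than two, with a bound that depends on $\theta$. The dimension exceeds one by Graczyk and Jones \cite{GJ02}.
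\item \emph{Almost every $\theta$.} Petersen and Zakeri \cite{PZ04} proved zero area.
\item \emph{High type.} Using the renormalization of Inou and Shishikura, Cheraghi \cite{Che13,Che19} proved zero area by a porosity argument. Cheraghi, DeZotti and Yang \cite{CDY} proved the second half of Theorem \ref{A}, and Corollary \ref{E}, in this class. Corollary \ref{F} in this class is due to Shishikura and Yang \cite{SY} and Cheraghi \cite{Che25}.
\item \emph{All $\theta$.} Lim \cite{Lim26a} proved porosity at almost every point, hence zero area. He also announced there a topological classification of $P_\theta$, from which Corollary \ref{F} would follow.
\end{enumerate}
We do not know of an earlier upper bound below two that is uniform in $\theta$, even for bounded type or for high type.

\subsection{The renormalization mechanism}

As in \cite{Lim26a}, we rely on the a priori bounds of Dudko and Lyubich \cite{DL22,DL26}. They provide a precompact sequence of sector renormalizations $f_n$ of $f_\theta$, each with an invariant continuum $H_n$ bounded by its postcritical set. The paper \cite{DL26} is a manuscript, and we use its results as they are stated in \cite{Lim26a}; see also \cite[\S4]{DLL}. From Lim's own results we use the size of the Siegel disk of $f_n$. These two inputs are Theorems \ref{thm:DL} and \ref{thm:size} below.

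\subsection{Outline of the proof}

A point $z$ of $H_0$ determines points $z_n\in H_n$, of heights $y_n=\log(1/|z_n|)$. Let $\alpha_n$ be the absolute value of the rotation number of $f_n$. In Section \ref{sec:log} we show that passing from level $n$ to level $n+1$ magnifies by about $\Lambda_n=\min\{1/\alpha_n,e^{y_n}\}$, and that
\[
y_n=\log\Lambda_n+\alpha_ny_{n+1}+O(1).
\]
For $y_n>\log(1/\alpha_n)+O(1)$ this is a form of the distortion lemma of \cite{Lim26a}. We need it at all heights.

Of the $\log\Lambda_n$ scales between the two levels, all but about $\log(1+y_{n+1})$ are porous. For the boundary of the Siegel disk, $y_{n+1}$ may here be measured from the lowest point of that boundary. So if porous scales are rare at a boundary point, its heights grow almost as fast as possible. In Section \ref{sec:por} we show that the point then overtakes an interior point of the Siegel disk, which is absurd. Porous scales therefore have a definite upper density, and Theorem \ref{B} follows by the mean porosity method of Koskela and Rohde \cite{KR97}.

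When $\theta$ is not Herman, heights can grow at the maximal rate forever without reaching the Siegel disk. In Section \ref{sec:two} we collect such points into a Cantor set of dimension close to two. Like \cite{CDY}, this part uses McMullen's nested construction \cite{McM87}. The resulting picture resembles that of hyperbolic exponential maps, where escaping points have dimension two \cite{McM87} and the rest of the Julia set has smaller dimension \cite{UZ03}.

\subsection{Further discussion}

Our $\delta$ comes from compactness, and we do not know its best value. We also do not settle the conjecture in \cite{Lim26a} that the postcritical set of \emph{every} quadratic polynomial has zero area. Its remaining cases are infinitely renormalizable, and the bounds used here do not cover them. See \cite{Lim26b} for recent progress in that direction.

\section{Sector renormalization}

\subsection{Notation}\label{ss:notation}

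Take $\theta_0=\theta\in(-\frac12,\frac12)$, and define $\theta_{n+1}\in(-\frac12,\frac12)$ by $\theta_{n+1}\equiv-1/\theta_n \pmod 1$. Put
\[
\alpha_n=|\theta_n|,\qquad \ell_n=\log\frac1{\alpha_n},\qquad B_n=\ell_n+\alpha_n\ell_{n+1}+\alpha_n\alpha_{n+1}\ell_{n+2}+\cdots.
\]
The number $\theta$ is \emph{Brjuno} if $B_0<\infty$. Let
\[
h_n(y)=e^y\ \text{ for }y\le\ell_n,\qquad h_n(y)=(y-\ell_n+1)/\alpha_n\ \text{ for }y\ge\ell_n.
\]
The number $\theta$ is \emph{Herman} if for every $n$ there is $m>n$ with $h_{m-1}\circ\dots\circ h_n(0)\ge B_m$. This is Yoccoz's characterization \cite{Yoc02}, in the form given in \cite[\S2]{CDY}.

Write $\e(w)=e^{2\pi iw}$, and call $\hgt w=2\pi\im w=\log(1/|\e(w)|)$ the \emph{height} of $w$. Calligraphic letters denote preimages under $\e$; for instance $\cH_n=\e^{-1}(H_n)$. A constant is \emph{universal} if it depends neither on $\theta$ nor on the level $n$. The letters $c,C>0$ and the symbols $O(\cdot)$ and $\asymp$ refer to universal constants unless we say otherwise.

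\subsection{Renormalization towers}

A \emph{sector} $S$ for a map $f$ is a Jordan domain bounded by two sides issuing from $0$ and a third arc. An iterate $f^{q'}$ sends the first side onto the second, and is univalent near each point of the first side. We count the first side, without its endpoints, as part of $S$. A \emph{gluing map} $\psi$ is a conformal isomorphism from $S$, with its sides identified by $f^{q'}$, onto $\D^*$, sending the vertex to $0$. Thus $\psi\colon S\to\D^*$ is a bijection with a univalent germ at every point. The image of the sides is the \emph{slit}.

\begin{theorem}[{\cite{DL22,DL26}; see \cite[\S\S2.2--2.5, 3.2, 3.3]{Lim26a}}]\label{thm:DL}
There are universal constants $0<R<R'<1$ and $K\ge1$ with the following property. For every irrational $\theta$ there are holomorphic maps $f_0=f_\theta$ and $f_n\colon\Dom f_n\to\D$, $n\ge1$, with $f_n(0)=0$ and $f_n'(0)=e^{2\pi i\theta_n}$, and compact sets $H_n\subset\Dom f_n$, such that:
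\begin{enumerate}
\item $H_n$ is a full continuum containing $0$ and a critical point of $f_n$. It is a union of arcs issuing from $0$, called internal rays, which are otherwise disjoint. The map $f_n$ is a homeomorphism of $H_n$ and permutes these rays as the rotation by $\theta_n$ permutes radii. The boundary $P_n=\partial H_n$ is the postcritical set of $f_n$. For $n\ge1$, $H_n\subset\D(0,R')$ and $f_n$ is univalent on $\D(0,R)$.
\item For $0\le m<n$ there is a sector $S_{m,n}$ for $f_m$, with gluing map $\psi_{m,n}$, such that $\psi_{m,n}(H_m\cap S_{m,n})=H_n\setminus\{0\}$ and $\psi_{0,n+1}=\psi_{n,n+1}\circ\psi_{0,n}$. The first return map of $f_m$ to $S_{m,n}$ projects under $\psi_{m,n}$ to $f_n$. The position of the sector among the internal rays, its gluing time and its two return times are those of the rigid rotation.
\item The slit of $\psi_{m,n}$ meets $H_n$ in one internal ray. Its complement in $\D$ has a lift $\Sigma_n$ under $\e$ contained in $\{|\re w|\le K\}$.
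\item Every sequence of pairs $(f_n,H_n)$, with $\theta$ and $n\geq1$ varying, has a subsequence converging to a pair $(f,H)$. The sets converge in the Hausdorff metric, and the maps converge uniformly on a neighborhood of $H$ and locally uniformly on $\D(0,R)$. The limit $f$ is a homeomorphism of $H$, and $f''(0)\ne0$ if $f'(0)=1$.
\end{enumerate}
\end{theorem}

The times in (2) are as follows. The sector $S_{n,n+1}$ has gluing time $1$ and return times $\lfloor1/\alpha_n\rfloor$ and $\lfloor1/\alpha_n\rfloor+1$. The sector $S_{0,n}$ has gluing time $q_{n-1}$ and return times in $[q_n/2,2q_n]$. Here $1=q_0<q_1<\cdots$ are the denominators of the nearest-integer continued fraction of $\theta$, so $q_n\asymp(\alpha_0\cdots\alpha_{n-1})^{-1}$.

Let $Z_n$ be the interior of $H_n$.

\begin{theorem}[{\cite[\S\S1.2, 4.3]{Lim26a}}]\label{thm:size}
If $B_n=\infty$, then $Z_n$ is empty. Otherwise $Z_n$ is the Siegel disk of $f_n$, and $\dist(0,\partial Z_n)\asymp e^{-B_n}$.
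\end{theorem}

Throughout, $X$ stands for one of the symbols $H$, $P$, $Z$, $\partial Z$. By invariance of domain, $f_n$ is a homeomorphism of $X_n$. Moreover,
\begin{equation}\label{eq:corr}
\psi_{m,n}(X_m\cap S_{m,n})=X_n\setminus\{0\}.
\end{equation}
Indeed, the germ of $\psi_{m,n}$ at any point identifies $H_m$ with $H_n$ locally. On the first side this holds because the gluing iterate is locally injective and is a homeomorphism of $H_m$.

Fix an integer $i_0$ equal to a large absolute multiple of $\lceil K\rceil$. It bounds the number of returns needed in \S\ref{ss:change} and \S\ref{ss:down}. Given $\eta$ and $M_0$, put
\[
\cK_n=\cH_n\cup\{\hgt\ge M_0\},\qquad \cN_n=\{w:\dist(w,\cK_n)<\eta\}.
\]
Call $w$ \emph{high} if $\hgt w>M_0-10$.

\begin{lemma}\label{lem:nbhd}
There are universal $\eta\in(0,\frac12)$, $M_0\ge100$ and $p$ such that the following hold for $n\ge1$ and $i\le i_0$.
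\begin{enumerate}
\item $\e(\cN_n)\subset\D$, and $f_n^i$ is defined, zero-free and at most $p$-to-one on $\e(\cN_n)$.
\item On high points, $f_n$ has a lift $F_n(w)=w+\theta_n+O(e^{-\hgt w})$, and $F_n^i$ is univalent and within distance $1$ of $w\mapsto w+i\theta_n$.
\item If $w$ is high and $f_n^i(\e(w))\in X_n$, then $w\in\cX_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
For a limit $(f,H)$, the map $f^i$ is holomorphic and nonconstant near $H$, and its only zero in $H$ is a simple zero at $0$. So (1) follows from compactness and Rouch\'e's theorem. Item (2) follows from Koebe's theorem on $\D(0,R)$. By compactness again, $f_n^i$ is univalent on a definite disk about $0$, and it keeps the rest of $H_n$ at a definite distance from $0$. This gives (3) for large $M_0$.
\end{proof}

\subsection{Functions of bounded valence}

Our changes of variables have critical points, so we replace Koebe's theorem by the following lemma. In this subsection, constants also depend on the valence.

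\begin{lemma}\label{lem:val}
Let $g$ be holomorphic and at most $p$-to-one on $\D(a,r)$, and put $\omega=\max_{|u-a|\le r/2}|g(u)-g(a)|$.
\begin{enumerate}
\item $|g'|\le C\omega/r$ on $\D(a,3r/4)$. If $|u-a|\le r/2$ and $0<t\le\frac14$, then $g(\D(u,tr))\supset\D(g(u),c(t)\omega)$.
\item If $g$ has no zeros, then $\omega\le C|g(a)|$, and $|g|\asymp|g(a)|$ on $\D(a,3r/4)$.
\item If $g'$ has no zeros, then $|g'|\asymp\omega/r$ and $|g''|\le C\omega/r^2$ on $\D(a,3r/4)$. Hence $g$ is univalent on every disk of radius $cr$ centered in $\D(a,r/2)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Normalize so that $a=0$, $r=1$, $g(0)=0$ and $\omega=1$. By Cartwright's theorem \cite[Theorem 2.3]{Hay94}, a $p$-valent function $\sum a_ku^k$ on $\D$ is bounded by $C(1-|u|)^{-2p}\max_{k\le p}|a_k|$. So the normalized functions form a compact family of nonconstant functions. All the claims follow from this and Hurwitz's theorem.
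\end{proof}

If $g$ is holomorphic on $\D(w,\eta)$, define its \emph{scale} at $w$ by
\[
\omega_g(w)=\max_{|u-w|\le\eta/2}|g(u)-g(w)|.
\]

\begin{lemma}[Chains]\label{lem:chain}
Let $w,w'\in\cK_n$ with $|w-w'|\le d$. They are joined by a chain of at most $C(d)$ points $u_i\in\cK_n$, with steps at most $\eta/2$, whose real parts stay within $2K$ of the interval between $\re w$ and $\re w'$. Let $g$ be continued analytically along the disks $\D(u_i,\eta)$, and be at most $p$-to-one on each. Then, with constants depending on $d$,
\[
\omega_g(w')\asymp\omega_g(w),\qquad |g(w')-g(w)|\le C\omega_g(w).
\]
If $g$ has no zeros, then also $|g(w')|\asymp|g(w)|$.
\end{lemma}

\begin{proof}
If one of the two points has height below $M_0$, follow its lifted internal ray up to height $M_0$. This ray stays in the closure of one integer translate of $\Sigma_n$. Join the two resulting points by a segment. The whole path has diameter at most $C(d)$, and a shortest chain in an $\eta/8$-net of it has the required properties. Now apply Lemma \ref{lem:val} at each step.
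\end{proof}

\section{Estimates in logarithmic coordinates}\label{sec:log}

\subsection{The change of variables}\label{ss:change}

Let $S=S_{m,n}$, with gluing map $\psi$ and gluing time $q'$. Include in $\Sigma_n$ the boundary arc corresponding to the first side of $S$. The other arc is its translate by some $\varepsilon=\pm1$. Given an integer $t$, define
\begin{equation}\label{eq:spread}
\Psi(w)=f_m^{\,t+jq'}\bigl(\psi^{-1}(\e(w))\bigr),\qquad w\in(\Sigma_n+\varepsilon j)\cap\cN_n.
\end{equation}
Here $j$ runs over an interval of integers for which $t+jq'$ lies between $0$ and $i_0$ times the smaller return time. By Lemma \ref{lem:nbhd}, the point $\psi^{-1}(\e(w))$ returns to $S$ at least $i_0$ times, so the formula makes sense. The pieces match along the sides, so $\Psi$ is holomorphic in the interior of its domain.

\begin{lemma}\label{lem:spread}
The map $\Psi$ omits the fixed points of $f_m$, has universally bounded valence, and is locally injective at high points. Moreover $\Psi(\cX_n)\subset X_m$, and
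\begin{equation}\label{eq:back}
\Psi(w)\in X_m\quad\Longrightarrow\quad f_n^{i_0}(\e(w))\in X_n.
\end{equation}
If $w$ is high or lies in $\cH_n$, then $\Psi(w)\in X_m$ if and only if $w\in\cX_n$.
\end{lemma}

\begin{proof}
Let $x=\psi^{-1}(\e(w))$, and let $t_i$ be its $i$-th return time to $S$. Then $\psi\circ f_m^{t_i}=f_n^i\circ\psi$ near $x$, and $t_{i_0}\ge t+jq'$. Together with \eqref{eq:corr} and Lemma \ref{lem:nbhd}, this gives local injectivity and the statements about $X$. The orbit of $x$ contains no fixed point, because return times are at least $2$.

For the valence, fix a value $a$ of $\Psi$, and let $k\ge0$ be the first time that $f_m^k(a)\in S$. If $\Psi(w)=a$, then $t+jq'+k=t_i$ for some $0\le i\le i_0$, and $f_n^i(\e(w))=\psi(f_m^k(a))$. This leaves at most $p(i_0+1)$ pairs $(i,\e(w))$. Each pair determines $j$, and hence $w$.
\end{proof}

Let $\xi_n$ be the map \eqref{eq:spread} for the sector $S_{n,n+1}$, with $t=\lceil100K/\alpha_n\rceil$ and $|j|\le t$. It is holomorphic on $\cN_{n+1}\cap\{|\re w|<90K/\alpha_n\}$, and $\xi_n(w+\varepsilon)=f_n(\xi_n(w))$.

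Any $\lfloor1/\alpha_n\rfloor+1$ consecutive images of $H_n\cap S_{n,n+1}$ cover $H_n\setminus\{0\}$, as they do for the rotation. So, given a real $x$ with $|x|\le10K/\alpha_n$, every point of $H_n\setminus\{0\}$ can be written as
\begin{equation}\label{eq:cover}
\xi_n(w),\qquad w\in\cH_{n+1},\quad |\re w-x|\le\frac1{2\alpha_n}+K+1\le\frac{2K}{\alpha_n}.
\end{equation}

\subsection{Distortion estimates}

For the rest of this section, fix $n\ge1$ and drop it from $f_n,\xi_n,\alpha_n,\ell_n$. After a complex conjugation we may assume that $\theta_n>0$, so $\varepsilon=1$. Let $\chi=\frac1{2\pi i}\log\xi$, for any local branch of the logarithm, and write
\[
y=\hgt w,\qquad Y(w)=\hgt\chi(w)\ge0,\qquad \Lambda(w)=\min\{1/\alpha,e^{Y(w)}\}\ge1.
\]

\begin{proposition}\label{prop:est}
For $w\in\cK_{n+1}$ with $|\re w|\le20K/\alpha$:
\begin{enumerate}
\item $\omega_\chi(w)\asymp1/\Lambda(w)$, and hence $|\chi'(w)|\asymp1/\Lambda(w)$ if $y\ge M_0$;
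\item $Y(w)=\log\Lambda(w)+\alpha y+O(1)$;
\item $\min\{1+y,1/\alpha\}\le C\Lambda(w)$;
\item $\chi'(w)/\alpha\to1$ uniformly as $\alpha y\to\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: the top of the strip.} Let $\Pi=\{|\re w|\le60K/\alpha,\ y\ge2M_0\}$ and $\rho(w)=\frac1{20}\min\{y,1/\alpha\}$. For $w\in\Pi$, Lemma \ref{lem:val} applies to $\xi$ on $\D(w,\rho(w))$ and gives
\begin{equation}\label{eq:upper}
|\chi'(w)|\le C/\rho(w).
\end{equation}
Take a single branch of $\chi$ on $\Pi$. The first return relation lifts to
\begin{equation}\label{eq:return}
\chi(G(w))=\chi(w)+1,
\end{equation}
where $G$ is the lift of $f_{n+1}^{-1}$ with $G(w)=w+1/\alpha+O(e^{-y})$. The integers implicit in this relation are determined by the cyclic order of the internal rays. They are therefore the same as for the rigid rotation, where $\chi$ is affine with slope $\alpha$.

For $|\re w|\le50K/\alpha$ and $y\ge3M_0$, let $I(w)=\alpha\int_0^{1/\alpha}\chi(w+x)\,dx$. By \eqref{eq:upper} and \eqref{eq:return}, $I'=\alpha+O(\alpha e^{-y})$, so $I(w)-\alpha w$ has bounded oscillation. If also $y\ge1/\alpha$, then $\chi=I+O(1)$ by \eqref{eq:upper}. Thus there is a real number $\kappa$ with
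\begin{equation}\label{eq:lin}
Y(w)=\alpha y+\kappa+O(1)\qquad\text{for }y\ge\max\{1/\alpha,3M_0\}.
\end{equation}

To prove (4), take any sequence of maps and points with $\alpha y\to\infty$. By \eqref{eq:upper}, the functions $u\mapsto\chi(w+u/\alpha)-\chi(w)$ have uniformly bounded derivatives on rectangles exhausting the strip $|\re u|<5$. By \eqref{eq:return}, any limit $g$ satisfies $g(u+1)=g(u)+1$. Then $g'$ extends to a bounded entire function, so $g'=1$.

By \eqref{eq:cover} with $x=0$, the critical point of $f$ in $H_n$ equals $\xi(w_0)$ for some $w_0\in\cH_{n+1}$. Note that $|\xi(w_0)|\ge R$.

\emph{Step 2: $\alpha\ge\alpha_*$}, where $\alpha_*$ is the universal constant chosen in Step 3. Now $\Lambda\asymp1$, so (3) is trivial. Item (1) holds at large heights by (4), and at the remaining points by Lemma \ref{lem:chain}. The same lemma extends \eqref{eq:lin} to all the points $w$ under consideration. Since $Y\ge0$ and $Y(w_0)\le\log(1/R)$, we get $\kappa=O(1)$. This is (2).

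\emph{Step 3: $\alpha<\alpha_*$.} By Theorem \ref{thm:DL}(4), there is a universal $r_0<R$ such that, for small $\alpha$,
\[
f(z)-z=z(z-\sigma)v(z),\qquad |v|\asymp1,\quad|v'|\le C\qquad\text{on }|z|\le r_0.
\]
Here $-\sigma v(0)=e^{2\pi i\alpha}-1$, so $|\sigma|\asymp\alpha$. Let $M\ge3M_0$ be a large universal constant, take $\alpha_*\le1/M$, and put $\Pi'=\Pi\cap\{y\ge M\}$. We will decrease $\alpha_*$ further once $M$ is fixed.

Following Yoccoz \cite{Yoc95}, we compare the derivative with a difference. By Lemma \ref{lem:val}(3) and $\xi(w+1)=f(\xi(w))$,
\begin{equation}\label{eq:abel}
\xi'=(f(\xi)-\xi)(1+O(1/\rho))\qquad\text{on }\Pi'.
\end{equation}
Wherever $|\xi|\le r_0$, this and \eqref{eq:upper} give $|\xi-\sigma|\le C/\rho$, and hence $|\xi|\le C/\rho<r_0$. Since $\xi\to0$ at the top of the connected set $\Pi'$, we conclude that
\begin{equation}\label{eq:small}
|\xi|\le C/\rho<r_0\qquad\text{on }\Pi'.
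\end{equation}

We use Shishikura's covering map $\tau(U)=\sigma/(1-e^{-2\pi i\alpha U})$ of $\widehat\C\setminus\{0,\sigma\}$ \cite{Shi98}. Since $\xi$ omits $0$ and $\sigma$, we can write $\xi=\tau\circ W$ on $\Pi'$. By \eqref{eq:abel} and \eqref{eq:small},
\[
W'=-\frac{\sigma\,\xi'}{2\pi i\alpha\,\xi(\xi-\sigma)}=1+O(1/M).
\]
Fix $M$ so that
\begin{equation}\label{eq:W}
|W'-1|\le1/10\qquad\text{on }\Pi'.
\end{equation}
For $w\in\cK_{n+1}$ with $|\re w|\le20K/\alpha$, let $w^*$ have the same real part as $w$ and height $\max\{y,M\}$. Continue $W$ from $w^*$ to $w$ along a chain. Lemma \ref{lem:chain} gives
\begin{equation}\label{eq:star}
W(w)=W(w^*)+O(1),\qquad|\xi(w)|\asymp|\xi(w^*)|,\qquad\omega_\chi(w)\asymp\omega_\chi(w^*).
\end{equation}
So it suffices to prove (1)--(3) on $\Pi'$.

By \eqref{eq:small}, $\hgt w_0<M$. Since $|\sigma/\xi(w_0)|\le C\alpha$, the point $W(w_0)$ is within bounded distance of $\alpha^{-1}\Z$. Choose the lift so that $W(w_0)=O(1)$. By \eqref{eq:W}, $|W|\le C/\alpha$ where $y\le1/\alpha$, and $\im W\ge-C/\alpha$ everywhere. Hence $|\xi-\sigma|=|\xi|e^{2\pi\alpha\im W}\ge c|\xi|$, and therefore
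\begin{equation}\label{eq:sigma}
|\xi-\sigma|\asymp|\xi|+\alpha\asymp1/\Lambda.
\end{equation}
By \eqref{eq:abel}, $|\chi'|\asymp|\xi-\sigma|$, which proves (1). Item (3) follows from (1) and \eqref{eq:upper}.

For $y\le1/\alpha$, the bound on $W$ gives $|\xi|\ge c\alpha$. So $Y=\log\Lambda+O(1)$, which is (2) in this range. At $y=1/\alpha$ we also have $|\xi|\le C\alpha$ by \eqref{eq:small}. Thus $\kappa=\ell+O(1)$, and \eqref{eq:lin} gives (2) for $y\ge1/\alpha$.
\end{proof}

\subsection{Holes between two levels}

Let $X$ be $P$ or $\partial Z$, assumed nonempty, and let $m_k$ be the least height of a point of $\cX_k$.

\begin{proposition}\label{prop:holes}
There is a universal $C_0\ge e^{M_0}$ with the following properties.
\begin{enumerate}
\item Let $w\in\cX_{n+1}$ with $|\re w|\le3K/\alpha$, and let $\Lambda=\Lambda(w)$. If
\[
C_0(1+y-m_{n+1})\le s\le\Lambda,
\]
then $\D(\chi(w),\eta s/4\Lambda)$ contains a disk of radius $cs/\Lambda$ disjoint from $\cX_n$.
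\item If $C\le t\le\ell$, then some disk of radius $c$, centered at height $t+O(1)$, is disjoint from $\cP_n$.
\end{enumerate}
\end{proposition}

\begin{proof}
With large constants, both hypotheses force $\alpha<\alpha_*$, so we may use Step 3 above. For (1), say that $s$ is \emph{good} if there is a disk of radius $\asymp s/\Lambda$, disjoint from $\cX_n$, within distance $O(s/\Lambda)$ of $\chi(w)$. We find two ranges of good values.

\emph{First range: $4(1+y-m_{n+1})\le s\le c\min\{y,1/\alpha\}$.} The disk $\D(w-is,s/2)$ consists of high points and lies below $\cX_{n+1}$. By Lemma \ref{lem:spread}, its image under $\chi$ misses $\cX_n$. By Lemma \ref{lem:val}(3), $\chi$ is univalent on $\D(w,2s)$ with $|\chi'|\asymp1/\Lambda$. So $s$ is good.

\emph{Second range: $C(1+y)\le s\le c\Lambda$.} Let $\hat w$ have height $M$ and the same real part as $w$. By \eqref{eq:W} and \eqref{eq:star}, $|W(w)-W(\hat w)|\le s/100$. We claim that $\tau$ sends the disk $V=\D(W(\hat w)-is,s/4)$ into the complement of $H_n$.

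Suppose not. By \eqref{eq:cover}, $\tau(U)=\xi(u)$ for some $U\in V$ and some $u\in\cH_{n+1}$ with $|\re(u-w)|\le0.6/\alpha$. By \eqref{eq:star}, the number $d=W(u^*)-W(\hat w)$ lies in $\D(k/\alpha-is,s/3)$ for some integer $k$. By \eqref{eq:W} and the convexity of $\Pi'$,
\[
|d-(u^*-\hat w)|\le|d|/9.
\]
If $k=0$, this gives $\im(u^*-\hat w)<0$, although $\hgt u^*\ge M$. If $k\ne0$, then, since $s\le c/\alpha$, it gives $|\re(u-w)|>0.8/\alpha$. Both are impossible, which proves the claim.

The function $L=\frac1{2\pi i}\log\tau$ satisfies $L'=\alpha(1-\tau/\sigma)$ and $L''=2\pi iL'(L'-\alpha)$. The estimate \eqref{eq:sigma} holds at $w$, since $\im W(w)\ge-C/\alpha$. So $|L'(W(w))|\asymp1/\Lambda$. As $\alpha\le1/\Lambda$, the differential equation shows that $L'$ is nearly constant on $\D(W(w),2c\Lambda)$ when $c$ is small. Hence $L(V)$ shows that $s$ is good.

Now let $s$ be as in (1), and take small universal constants $c_1,c_2$. If $c_1s\ge C(1+y)$, then $c_1s$ is in the second range. Otherwise $c_2c_1s$ is in the first range, provided $C_0$ is large. For small $c_1$ the resulting disk lies in $\D(\chi(w),\eta s/4\Lambda)$. This proves (1).

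For (2), consider the points $w_0+j$ for $0\le j\le1/(2\alpha)$. They lie in $\cP_{n+1}$, because the critical point cannot be interior to $H_n$, and their heights are below $M$. By Lemma \ref{lem:chain}, $Y(w_0+j)$ changes by $O(1)$ at each step, and it starts at $O(1)$. We have $|W(w_0+j)-j|\le j/10+C$. So at the last $j$ we get $|\xi|\asymp\alpha$, that is, $Y=\ell+O(1)$. Choose $j$ with $Y(w_0+j)=t+O(1)$, and apply (1) with $s=\Lambda$.
\end{proof}

\section{Porosity}\label{sec:por}

\subsection{Going down the renormalization tower}\label{ss:down}

Let $z\in H_0\setminus\{0\}$. By \eqref{eq:cover}, $z$ has an \emph{itinerary}: points $z_n\in H_n$ and $w_n\in\cH_n$ with
\[
z_0=z,\qquad z_n=\xi_n(w_{n+1}),\qquad z_{n+1}=\e(w_{n+1}),\qquad|\re w_{n+1}|\le2K/\alpha_n.
\]
If $z\in X_0$, then $w_n\in\cX_n$ for all $n\geq1$. Put $y_n=\hgt w_n$ and $\Lambda_n=\min\{1/\alpha_n,e^{y_n}\}$. Let $\chi_n$ be the branch of $\frac1{2\pi i}\log\xi_n$ sending $w_{n+1}$ to $w_n$. For $n\ge2$, consider the germ
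\[
\Psi_n=\xi_0\circ\chi_1\circ\dots\circ\chi_{n-1}\colon(\C,w_n)\to(\C,z).
\]

\begin{lemma}\label{lem:chart}
The germ $\Psi_n$ extends to $\Omega_n=\cN_n\cap\{|\re(w-w_n)|<10K\}$ as a map of the form \eqref{eq:spread} for the sector $S_{0,n}$. Its image contains at most $C$ of the points $f_0^s(z)$, $0\le s\le q_n$.
\end{lemma}

\begin{proof}
Near $w_{k+1}$, the definition of $\xi_k$ applies $f_k$ between $90K/\alpha_k$ and $250K/\alpha_k$ times. For $k\ge1$, each application is one return of $f_0$ to $S_{0,k}$. By induction, for $w$ near $w_n$ we get $\Psi_n(w)=f_0^{t(w)}(\psi_{0,n}^{-1}(\e(w)))$, where
\[
90Kq_{n-1}\le t(w)\le500K\sum_{k<n}q_k/\alpha_k\le CKq_n
\]
with an absolute constant $C$. One value of $t(w)$ occurs for uncountably many $w$ in one translate of $\Sigma_n$. By the identity theorem, $\Psi_n$ agrees near $w_n$ with the corresponding map \eqref{eq:spread}. On $\Omega_n$ the exponents differ from that value by at most $20Kq_{n-1}$, so they are in the allowed range by the choice of $i_0$.

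Suppose that $f_0^s(z)=\Psi_n(w)=f_0^{t+jq_{n-1}}(x)$, with $x\in S_{0,n}$. Let $t'$ be the $i_0$-th return time of $x$. There are $O(1)$ possible values of $j$ and of $t'$. The number $s+t'-t-jq_{n-1}$ is a time in $[0,Cq_n]$ at which the orbit of $z$ visits $S_{0,n}$, and there are $O(1)$ such times. So there are $O(1)$ possible values of $s$.
\end{proof}

Define $r_n=\omega_{\Psi_n}(w_n)$ and $\lambda_n=\log(1/r_n)$.

\begin{lemma}\label{lem:scales}
We have $\lambda_{n+1}-\lambda_n=\log\Lambda_n+O(1)$, and $\lambda_{n+k}-\lambda_n\ge ck-C$ for all $k\ge0$.
\end{lemma}

\begin{proof}
By Proposition \ref{prop:est}(1) and Lemma \ref{lem:val}(1), there is a small universal $t$ such that $\chi_n(\D(w_{n+1},t))$ contains $\D(w_n,c/\Lambda_n)$ and is contained in $\D(w_n,\eta/2\Lambda_n)$. On $\D(w_{n+1},t)$ we have $\Psi_{n+1}=\Psi_n\circ\chi_n$. If $y_n\ge M_0$, apply Lemma \ref{lem:val}(3) to $\Psi_n$. Otherwise $\Lambda_n\asymp1$, and we apply Lemma \ref{lem:val}(1). In both cases $r_{n+1}\asymp r_n/\Lambda_n$.

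For the second claim, consider the distinct points $a_n=f_0^{q_{n-1}}(z)=\Psi_n(w_n\pm1)$. By Lemma \ref{lem:chain}, $|a_n-z|\le Cr_n$, and $\Psi_n(\Omega_n)$ contains $\D(z,cr_n)$ and $\D(a_n,cr_n)$. By Lemma \ref{lem:chart}, each of these two disks contains at most $C'$ of the points $a_k$ with $k\le n$, for a universal integer $C'$. This has two consequences.

First, for any $r>0$, only $O(1)$ indices satisfy $r\le r_n\le2r$. Indeed, the corresponding points $a_n$ lie in a disk of radius $O(r)$, which splits into $O(1)$ cells of diameter less than $cr$. Given finitely many of these points in one cell, the disk $\D(a_n,cr_n)$ of largest index contains them all.

Second, $r_{n'}\le Cr_n$ for $n'>n$. For $n'\le n+C'$ this follows from the first claim of the lemma. For larger $n'$, the points $a_n,\dots,a_{n+C'}$ are within $O(r_n)$ of $z$, and they cannot all lie in $\D(z,cr_{n'})$.

So if $r_{n+k}\ge r_n/2$, then $r_n,\dots,r_{n+k}$ are all comparable, and $k=O(1)$. The second claim follows.
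\end{proof}

\subsection{Definite holes}

Let $X$ be $P$ or $\partial Z$, let $z\in X_0\setminus\{0\}$, and put $d_n=y_n-m_n\ge0$. By a \emph{hole of size $r$} we mean a disk of radius at least $cr$, disjoint from $X_0$ and contained in $\D(z,Cr)$.

\begin{lemma}\label{lem:holes}
Let $n\ge2$.
\begin{enumerate}
\item If $d_n\le L$, there is a hole of size $r_n$, with constants depending on $L$.
\item If $C_0(1+d_{n+1})\le s\le\Lambda_n$, there is a hole of size $r_ns/\Lambda_n$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g=\frac1{2\pi i}\log(f_n^{i_0}\circ\e)$. On $\cK_n$ we have $\omega_g\asymp1$ and $\hgt g(w)=\hgt w+O(1)$. This holds above height $M_0$ by Lemma \ref{lem:nbhd}, and below it by Lemma \ref{lem:chain}. Choose $x\in\cX_n$ with $|\re(x-w_n)|\le1$ such that $g(x)$ is a lowest point of $\cX_n$. Then $|x-w_n|\le L+C$.

By Lemma \ref{lem:val}(1), $\D(x,\eta/2)$ contains a disk of radius $c$ that $g$ sends strictly below $\cX_n$. By \eqref{eq:back}, its image under $\Psi_n$ misses $X_0$. By Lemmas \ref{lem:val} and \ref{lem:chain}, this image contains a hole of size $r_n$.

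(2) Here $y_n\ge\log C_0\ge M_0$. So $\Psi_n$ is locally injective on $\D(w_n,\eta)$, and sends points outside $\cX_n$ to points outside $X_0$. Apply Lemma \ref{lem:val}(3) and push forward the disk given by Proposition \ref{prop:holes}(1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{C}]
Take $X=P$, and let $L$ be a large universal constant. Since $r_n\to0$, it suffices to find a hole of size $r_n$ for infinitely many $n$.

If $y_n\le L$, Lemma \ref{lem:holes}(1) provides one. If $L<y_n\le\ell_n$, take the disk from Proposition \ref{prop:holes}(2) with $t=y_n$. After an integer translation, its center has real part within $1$ of $\re w_n$, lies within bounded distance of $w_n$, and has height above $M_0$. By Lemmas \ref{lem:val}, \ref{lem:chain} and \ref{lem:spread}, its image under $\Psi_n$ contains a hole of size $r_n$.

In the remaining case, $y_n>\max\{L,\ell_n\}$ for all large $n$. Proposition \ref{prop:est}(2) then gives $y_n\ge\ell_n+\alpha_ny_{n+1}-C$. Iterating, and using $\alpha_k<1/2$, we get $y_n\ge B_n-2C$. By Theorem \ref{thm:size}, $\cZ_n$ contains a unit disk at bounded distance directly above $w_n$. Its image under $\Psi_n$ lies in $Z_0$, and again contains a hole of size $r_n$.
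\end{proof}

\subsection{The boundary of the Siegel disk}

\begin{proposition}\label{prop:mean}
There are universal $\epsilon,\kappa>0$ such that, for every Brjuno $\theta$ and every $z\in\partial Z_0$, the positive integers that are $\epsilon$-porous scales of $\partial Z_0$ at $z$ have upper density at least $\kappa$.
\end{proposition}

\begin{proof}
Take $X=\partial Z$ and a large universal constant $L$. Put
\[
\nu_n=\max\Bigl\{0,\log\frac{\Lambda_n}{1+d_{n+1}}\Bigr\},\qquad N_n=\max\{0,\nu_n-\log C_0\}+\mathbf 1_{\{d_n\le L\}}.
\]

\emph{Step 1: counting porous scales.} By Lemma \ref{lem:holes}, there is a universal $\epsilon$ such that, for each $n$, at least $N_n$ integers in $[\lambda_n-C,\lambda_n+N_n]$ are $\epsilon$-porous scales. Since $\nu_n\le\log\Lambda_n$, Lemma \ref{lem:scales} shows that these intervals lie in $[\lambda_n-C,\lambda_{n+1}+C]$ and have bounded overlap.

Suppose that the upper density is less than a small $\kappa$. For large $n$ we get $\sum_{k\le n}N_k\le C\kappa(\lambda_n+N_n)$, and hence
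\begin{equation}\label{eq:few}
\sum_{k\le n}N_k\le2C\kappa\lambda_n.
\end{equation}
We will reach a contradiction when $\kappa$ is a sufficiently small universal constant.

\emph{Step 2: the heights grow fast.} Apply \eqref{eq:cover} and Proposition \ref{prop:est}(2) to a lowest point of $\cX_n$. This gives $m_n\ge\alpha_nm_{n+1}-C$. Applying Proposition \ref{prop:est}(2) to $w_{n+1}$ and subtracting,
\begin{equation}\label{eq:d}
d_n\le\log\Lambda_n+\alpha_nd_{n+1}+C.
\end{equation}
Let $u_n=\log(1+d_n)$. By the definition of $N_n$,
\begin{equation}\label{eq:u}
u_{n+1}\ge\log\Lambda_n-N_n-\log C_0.
\end{equation}
We claim that, for a universal $C_1\geq1$,
\begin{equation}\label{eq:pot}
u_{n+1}-u_n+C_1N_n\ge c(1+\log\Lambda_n).
\end{equation}
There are three cases.
\begin{itemize}
\item If $d_n\le L$, then $N_n\ge1$ and $u_n\le\log(1+L)$. So \eqref{eq:pot} follows from \eqref{eq:u} for large $C_1$.
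\item If $d_n>L$ and $\alpha_nd_{n+1}\ge\frac34d_n$, then $u_{n+1}-u_n\ge\ell_n+\log0.7$. This suffices, since $\ell_n\ge\log2$ and $\ell_n\ge\log\Lambda_n$.
\item Otherwise \eqref{eq:d} gives $\log\Lambda_n\ge d_n/5$. As $L$ is large, $u_n+\log C_0+1\le\frac12\log\Lambda_n$, and \eqref{eq:pot} follows from \eqref{eq:u}.
\end{itemize}
By Lemma \ref{lem:scales}, the right side of \eqref{eq:pot} is at least $c'(\lambda_{n+1}-\lambda_n)$ for a universal $c'>0$. Sum over the levels and use \eqref{eq:few} with small $\kappa$. We obtain a universal $a>0$ such that, for all large $n$,
\begin{equation}\label{eq:fast}
1+d_n\ge e^{a\lambda_n},\qquad\nu_n\le\lambda_n.
\end{equation}

\emph{Step 3: overtaking an interior point.} Fix a large $n_0$, and choose a point of $\cZ_{n_0}$ of height at most $m_{n_0}+1$. Its image under $\e$ belongs to the itinerary of some $z'\in Z_0\setminus\{0\}$. We mark the quantities attached to $z'$ with primes. Let $g_n=y_n-y_n'$. We claim that, for a small universal $b\in(0,a/2)$,
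\begin{equation}\label{eq:gap}
g_n\ge e^{b\lambda_n}\qquad\text{for all }n\ge n_0.
\end{equation}
For $n=n_0$ this follows from \eqref{eq:fast}. Assume it for $n$, and let $\phi(y)=\log\min\{1+y,1/\alpha_n\}$. By the definition of $\nu_n$, we have $\log\Lambda_n\le\phi(y_{n+1})+\nu_n$. By Proposition \ref{prop:est}(3), $\log\Lambda_n'\ge\phi(y_{n+1}')-C$. So Proposition \ref{prop:est}(2) gives
\[
g_n\le\alpha_ng_{n+1}+\phi(y_{n+1})-\phi(y_{n+1}')+\nu_n+C.
\]
If $1+y_{n+1}'\le\frac12(1+y_{n+1})$, then $g_{n+1}\ge\frac12(1+d_{n+1})$, and \eqref{eq:fast} completes the induction. Otherwise $\phi(y_{n+1})-\phi(y_{n+1}')\le\log2$. Since $\nu_n\le\lambda_n$ and $\lambda_n$ is large, we get $g_{n+1}\ge0.9\,g_n/\alpha_n$. For small $b$,
\[
\log(0.9/\alpha_n)\ge b(\ell_n+C)\ge b(\lambda_{n+1}-\lambda_n),
\]
which completes the induction in this case too.

By \eqref{eq:gap}, $|z_n|<|z_n'|$ for all $n\ge n_0$. The circle about $0$ through $z_n'$ meets $Z_n$. It is not contained in $Z_n$, because it surrounds $z_n\notin Z_n$ and $H_n$ is full. So it meets $\partial Z_n$, and $\partial\cZ_n$ has a point within distance $1$ of $w_n'$. Apply the map $\Psi_n$ attached to $z'$. Lemma \ref{lem:chain} gives $\dist(z',\partial Z_0)\le Cr_n'$. Since $r_n'\to0$, this contradicts $z'\in Z_0$.
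\end{proof}

The next lemma is a variant of the theorem of Koskela and Rohde \cite{KR97}. Upper density suffices because we only estimate Hausdorff dimension.

\begin{lemma}\label{lem:KR}
Let $E\subset\C$ be compact. Suppose that at each point of $E$ the $\epsilon$-porous positive integers have upper density at least $\kappa$. Then $\dim_HE\le2-\delta$, where $\delta>0$ depends only on $\epsilon$ and $\kappa$.
\end{lemma}

\begin{proof}
Consider the Whitney squares $Q$ of $\C\setminus E$ that meet the unit neighborhood of $E$. Let $\Phi=\sum_Q\mathbf1_{AQ}$, where $AQ$ is the concentric dilate by a large factor $A=A(\epsilon)$. For $\varphi\ge0$ we have $\int\varphi\Phi\le CA^2\sum_Q\int_Q\mathcal M\varphi$, where $\mathcal M$ is the Hardy--Littlewood maximal operator. By duality and the maximal theorem,
\[
\|\Phi\|_k\le CA^2k\,\bigl|\textstyle\bigcup Q\bigr|^{1/k}\qquad\text{for }k\ge2.
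\]
As $\Phi$ has bounded support, $\int(e^{a\Phi}-1)<\infty$ for some $a=a(\epsilon)>0$.

An $\epsilon$-porous scale $k$ at $z$ yields a square $Q$ of side comparable to $e^{-k}$ with $\D(z,e^{-k})\subset AQ$. Each square arises from boundedly many $k$. Let $E_N$ be the set of points with at least $\kappa N/2$ porous scales in $[1,N]$. Then $\Phi\ge c(\epsilon)\kappa N$ on the $e^{-N}$-neighborhood of $E_N$. This neighborhood therefore has area at most a constant times $e^{-\delta N}$, where $\delta=ac(\epsilon)\kappa$. So $E_N$ is covered by a constant times $e^{(2-\delta)N}$ disks of radius $e^{-N}$. Every point of $E$ lies in infinitely many $E_N$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{B} and of the first half of Theorem \ref{A}]
Theorem \ref{B} follows from Proposition \ref{prop:mean} and Lemma \ref{lem:KR}. If $\theta$ is Herman, the critical point lies on $\partial Z_\theta$ by \cite{Her85}, so $P_\theta=\partial Z_\theta$.
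\end{proof}

\section{Dimension two}\label{sec:two}

\subsection{Inverse branches}

A \emph{branch of level $n\geq1$} is a branch $g$ of $\frac1{2\pi i}\log\xi_n$ on a disk in $\{\hgt\ge M_0,\ |\re w|\le20K/\alpha_n\}$. It sends $\cP_{n+1}$ into $\cP_n$. By Proposition \ref{prop:est}(2),(3) and the formula for $h_n$,
\begin{equation}\label{eq:h}
\hgt u\le h_n(\hgt g(u)+C).
\end{equation}

\begin{lemma}\label{lem:branch}
There are universal constants $M_1<M_2$ such that, for $n\ge1$ and any point $\zeta$ of height $t\ge M_2$, the following hold.
\begin{enumerate}[label=\textnormal{(\alph*)}]
\item If $t\ge\ell_n+M_1$, there are a point $w$ with $\hgt w\ge\frac32t$ and a univalent branch $g$ of level $n$ on $\D(w,4)$, with $g(w)=\zeta$ and $|g'|\le0.6$.
\item If $t<\ell_n+M_1$, there are a disk of radius $ce^t$, lying above height $ce^t$, and a univalent branch $g$ of level $n$ on it, with $|g'|\asymp e^{-t}$ and image in $\D(\zeta,1)$.
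\end{enumerate}
\end{lemma}

\begin{proof}
The continuum $H_n$ joins $0$ to a point of modulus at least $R$. So there is $\zeta'\in\cH_n$ of height $t$ with $|\zeta-\zeta'|\le\frac12$. Write $\zeta'=g(w')$, with $w'$ as in \eqref{eq:cover} for $x=0$ and $g$ a local branch of $\frac1{2\pi i}\log\xi_n$.

(a) By Proposition \ref{prop:est}(2), $\alpha_n\hgt w'\ge M_1-C$. For large $M_1$, Proposition \ref{prop:est}(4) gives $|g'/\alpha_n-1|\le\frac1{10}$ on $\D(w',3/\alpha_n)$. So $g$ is univalent there, and $\zeta=g(w)$ for some $w\in\D(w',1/\alpha_n)$. Finally, $\hgt w\ge(t-\ell_n-C)/\alpha_n\ge\frac32t$, because $1/\alpha_n\ge2$ and $M_1$ is large.

(b) Now $\Lambda=\Lambda(w')\asymp e^t$, which is large if $M_2$ is. Let $w''$ have the same real part as $w'$ and height $\max\{\hgt w',M_0\}$. Continuing $g$ along a chain, we get $|g(w'')-\zeta'|\le C/\Lambda$. Above height $M_0$, Proposition \ref{prop:est}(1) gives $|g'|\asymp1/\Lambda$ as long as $|g-\zeta'|\le\frac12$. So for a small $c_1$, both estimates hold on $\D(w'',c_1\Lambda)\cap\{\hgt\ge M_0\}$. Apply Lemma \ref{lem:val}(3) to $\D(w''+ic_1\Lambda/2,c_1\Lambda/4)$.
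\end{proof}

\subsection{A Cantor set in the postcritical set}

Let $\theta$ be non-Herman. Let $C_2$ be a large universal constant, and let $M_3$ be any sufficiently large number. We first find $n_0\ge1$ and a sequence $(x_n)_{n\ge n_0}$ with
\begin{equation}\label{eq:barrier}
x_{n_0}\ge M_3,\qquad h_n(x_n+C_2)\le x_{n+1},\qquad x_n\le B_n-C_2.
\end{equation}
By the definition of Herman numbers, there is an orbit $a_{n+1}=h_n(a_n)$, starting from $0$ at some level, with $a_n<B_n$ at all later levels. It tends to infinity, since $h_n(y)\ge y+1$. We have $h_n'\ge2$ on $[1,\infty)$, so $x_n=a_n-2C_2$ satisfies \eqref{eq:barrier} for large $n_0$.

Call $D=\D(\zeta,2)$ an \emph{admissible disk of level $n$} if $M_3\le\hgt\zeta\le x_n$, and write $2D=\D(\zeta,4)$. Every admissible disk of level $n$ meets $\cP_n$. Indeed, the circle about $0$ through $\e(\zeta)$ meets $H_n$, and by Theorem \ref{thm:size} it is not contained in $Z_n$.

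\begin{lemma}\label{lem:pack}
Let $N\ge10$, and let $D$ be admissible of level $n$. There are finitely many admissible disks $D_i$ of deeper levels, and univalent maps $G_i\colon2D_i\to D$ with disjoint images, such that the sets $G_i(D_i)$ have total area at least a universal constant. Each $G_i$ is a composition of branches of consecutive levels starting from $n$. Either it consists of $N$ branches of type \textnormal{(a)}, or its deepest branch is of type \textnormal{(b)} and the others are of type \textnormal{(a)}.
\end{lemma}

\begin{proof}
Let $\zeta$ be the center of $D$, and let $|\zeta_0-\zeta|\le\frac12$. Apply Lemma \ref{lem:branch}(a) repeatedly, starting from $\zeta_0$, to get points $\zeta_1,\zeta_2,\dots$ of increasing heights. Stop at $\zeta_j$ if $j=N$ or if (a) no longer applies. The composition $G$ of these $j$ branches is univalent on $\D(\zeta_j,4)$, sends $\zeta_j$ to $\zeta_0$, and has $|G'|\le0.6^j$.

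If $j=N$, attach to $\zeta_0$ the disk $\D(\zeta_N,2)$ with the map $G$. If $j<N$, apply Lemma \ref{lem:branch}(b) at $\zeta_j$. Fill a definite fraction of the resulting disk with disjoint disks of radius $4$. Attach to $\zeta_0$ the concentric disks of radius $2$, each with the map $G\circ g$.

All these disks are admissible. The lower bound on their heights comes from Lemma \ref{lem:branch}, and the upper bound from \eqref{eq:h} and \eqref{eq:barrier}. Their doubles are mapped into $D$. Put $r=|G'(\zeta_j)|$. By Koebe's theorem, the images of the doubles lie in $\D(\zeta_0,Cr)$, and the images of the disks have total area at least $cr^2$.

The disks $\D(\zeta_0,Cr)$ cover $\overline\D(\zeta,\frac12)$. Take a finite subcover, and apply Vitali's lemma to get a disjoint subfamily of definite total area. Keep the disks and maps attached to its members.
\end{proof}

Start from one admissible disk of level $n_0$ and apply Lemma \ref{lem:pack} repeatedly. The value of $N$ may depend on the generation. A \emph{piece of generation $k$} is the image of a closed admissible disk under the resulting $k$-fold composition.

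That composition is univalent on the double of the disk. So by Koebe's theorem, the pieces of generation $k+1$ fill at least a universal fraction $c_*\in(0,1)$ of each piece of generation $k$. Every piece meets $\cP_{n_0}$, and the diameters tend to zero. Hence the intersection $A$ of the generations lies in $\cP_{n_0}$.

As in \cite{McM87}, give the initial disk a mass equal to its area, and divide the mass of each piece among its children in proportion to area. This defines a measure $\mu$ on $A$, with $\mu(Q)\le c_*^{-k}|Q|$ for each piece $Q$ of generation $k$. If these pieces have diameter at most $\beta_k$, then
\begin{equation}\label{eq:frost}
\mu(\D(x,r))\le4\pi c_*^{-k}r^2\qquad\text{for all }x\text{ and all }r\ge\beta_k.
\end{equation}
By \eqref{eq:corr}, the local branches of $\psi_{0,n_0}^{-1}\circ\e$ send $A$ into $P_\theta$. They are locally bi-Lipschitz.

\subsection{Proofs of the lower bounds}

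\begin{proof}[Proof of the second half of Theorem \ref{A}]
Use the same $N$ in every generation. Each $G_i$ then satisfies $|G_i'|\le\beta=\max\{0.6^N,Ce^{-M_3}\}$, so we may take $\beta_k=4\beta^k$. By \eqref{eq:frost} and the mass distribution principle,
\[
\dim_HP_\theta\ge\dim_HA\ge2-\frac{\log c_*}{\log\beta}.
\]
Let $N$ and $M_3$ tend to infinity.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
Choose integers $1\le l_1<l_2<\cdots$ so large that, with $\beta_k=4\cdot0.6^{l_k}$,
\[
\varphi(r)\ge(k+1)c_*^{-(k+1)}r^2\qquad\text{for }r\le\beta_k.
\]
Every sequence of integers at least $2$ occurs as $(\lfloor1/\alpha_n\rfloor)_n$; see \cite[\S2.2]{Lim26a}. Choose $\theta$ with $\lfloor1/\alpha_n\rfloor=2$ for $n\notin\{l_k\}$, and with the remaining entries so large that $\theta$ is not Brjuno. Then $B_n=\infty$ for all $n$, so \eqref{eq:barrier} can be satisfied with $n_0=1$.

Use $N=l_k+10$ in generation $k$. Branches of type (b) occur only at the levels $l_j$. By induction, the disks of generation $k$ have level greater than $l_k$. All branches have derivative at most $0.6$ in modulus, so the pieces of generation $k$ have diameter at most $\beta_k$.

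For $\beta_{k+1}\le r<\beta_k$, \eqref{eq:frost} gives $\mu(\D(x,r))\le4\pi c_*^{-(k+1)}r^2$. Now transfer to $P_\theta$ a part of $\mu$ of positive mass, by a bi-Lipschitz branch of $\psi_{0,1}^{-1}\circ\e$. By the choice of the $l_k$, the new measure gives disks of radius $r$ a mass $o(\varphi(r))$, uniformly as $r\to0$. Hence $P_\theta$ has infinite Hausdorff $\varphi$-measure.
\end{proof}

\end{document}
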